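\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\wk}{\rightharpoonup}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\begin{document}

\title{Strange attractors and universality for the two-dimensional Navier--Stokes equations in the presence of steady sources and sinks}
\author{Claude}
\date{Autonomous unpublished manuscript}
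\maketitle

\begin{abstract}
We consider a viscous incompressible fluid in a bounded planar domain, driven only by steady sources and sinks. The velocity vanishes on the outer wall and takes prescribed time-independent values on finitely many small circles. There is no body force.

We prove that any dissipative ordinary differential equation describes, up to an arbitrarily small $C^r$ error, the whole long-time dynamics of such a flow: the Navier--Stokes equations have an invariant manifold which carries this dynamics and attracts every solution exponentially. In particular these equations have strange attractors. For suitable sources and sinks, no steady or periodic solution is stable, and an open dense set of initial velocities is attracted by an Anosov flow of arbitrarily large dimension. The starting point is that an array of small swirling sources and sinks can exert a negative drag.
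\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the long-time behaviour of a planar incompressible fluid which is set in motion by sources and sinks. The geometry is that of Yudovich's flow-through problem \cite{Yud64}, in the form used by Bravin and Sueur \cite{BS}. These authors obtain perfect flows as limits of viscous flows with an artificial boundary condition, and they suggest considering more physical conditions. Here we keep the viscosity and prescribe the full velocity on the boundary. We ask which motions can persist when the data do not depend on time.

Let $\Omega\subset\R^2$ be a smooth, bounded, simply connected domain. Let $(\cS^j)_{j\in\cI}$ be finitely many disjoint closed discs in $\Omega$, split into sources ($j\in\cI^+$) and sinks ($j\in\cI^-$). The fluid fills $\cF=\Omega\setminus\bigcup_j\cS^j$, and its velocity $u$ and pressure $p$ solve
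\begin{subequations}\label{NS}
\begin{align}
\partial_tu+u\cdot\nabla u+\nabla p&=\nu\Delta u&&\text{in }\R^+\times\cF,\\
\div u&=0&&\text{in }\R^+\times\cF,\\
u&=u_b&&\text{on }\R^+\times\partial\cF.
\end{align}
\end{subequations}

\begin{Definition}[Steady configuration]
A steady configuration is a pair $(\cF,u_b)$, where $u_b$ is smooth, independent of time and zero on $\partial\Omega$, and where its outward normal component $g$ satisfies
$$\int_{\partial\cF}g=0,\qquad g<0\ \text{ on }\partial\cS^j,\ j\in\cI^+,\qquad g>0\ \text{ on }\partial\cS^j,\ j\in\cI^-.$$
\end{Definition}

These are the source-sink compatibility conditions of \cite{BS}. The system \eqref{NS} defines a global semiflow on the affine space $\cX$ of divergence free fields in $L^2(\cF)$ with normal trace $g$. Rescaling time and velocity, we take $\nu=1$ in all the proofs.

\subsection{Notation}

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and norm of $L^2$, and we set
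$$H=L^2(\Omega;\R^2),\qquad V=\{w\in H^1_0(\Omega;\R^2):\div w=0\}.$$
For a smooth open set $\cO\subset\Omega$, $V(\cO)$ is the space of $w\in V$ which vanish outside $\cO$. We set $w^\perp=(-w_2,w_1)$ and $\omega_w=\curl w$. When $\R^2$ is identified with $\mathbb C$ we have $w^\perp=iw$, and the dot still denotes the real scalar product.

The form $b(u,w,v)=\int(u\cdot\nabla w)\cdot v$ satisfies, on $V$,
\begin{equation}\label{lady}
\begin{gathered}
b(u,w,v)=-b(u,v,w),\qquad |b(u,w,v)|\le\|u\|_{L^4}\|w\|_{L^4}\|\nabla v\|,\\
\|w\|_{L^4}^2\le C\|w\|\|\nabla w\|.
\end{gathered}
\end{equation}
It is sequentially weakly continuous on $V^3$. We set $B(u,w)=b(u,w,\cdot)$.

\subsection{Drag of a small swirling hole}

We begin with a formal computation, which is justified in Section \ref{sec-hom}. Around a hole of radius $\rho$ consider the steady flow $4\kappa e_\theta/r$, with $\kappa>0$ small. Let $W(s)$ be the mean of a perturbation over the circle $r=\rho e^s$, where $0<s<L$ and $L$ is large. At leading order the steady linearized equation reads $\ddot W=2i\kappa\dot W$, with $W(0)=0$. The corresponding loss of energy is
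$$4\pi\kappa\cot(\kappa L)\,|W(L)|^2.$$
As $\kappa\to0$ we recover the usual drag coefficient $4\pi/L$ of a thin cylinder. For $\pi/2<\kappa L<\pi$ the coefficient is negative.

\subsection{Two intermediate models}

Many such holes will produce, in the limit, the \emph{Brinkman system}
\begin{equation}\label{brink}
\partial_tw+w\cdot\nabla w-\Delta w+M(x)w+\nabla p=f(x)\ \text{ in }\cO,\qquad w(t)\in V(\cO).
\end{equation}
Here the smooth matrix field $M$ and the smooth force $f$ are arbitrary. In particular $M$ has no sign.

Near a highly degenerate threshold of stability, \eqref{brink} will in turn reduce to the \emph{network}
\begin{equation}\label{net}
\xi_j'=-|\xi_j|^2\xi_j+(D\xi)_j+d_j,\qquad \xi=(\xi_1,\dots,\xi_N)\in(\R^2)^N.
\end{equation}
The integer $N$, the real $2N\times2N$ matrix $D$ and the vector $d$ are arbitrary as well.

\section{A first look at the main results}

Here is an informal version of what we prove.

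\begin{Theorem}\label{th-rough}
In any container $\Omega$ and for any viscosity, steady sources and sinks can be arranged so as to obtain either of the following.
\begin{enumerate}[(i)]
\item The long-time behaviour of all solutions of \eqref{NS} is governed by a vector field as close as one wishes to a given dissipative vector field on $\R^n$.
\item Every solution outside a closed nowhere dense set converges to one and the same uniformly hyperbolic chaotic attractor, whose dimension is as large as one wishes.
\end{enumerate}
\end{Theorem}

The precise statements are Theorems \ref{th-main} and \ref{th-chaos}. Let us first place them in the literature.

\begin{itemize}
\item For perfect fluids the Cauchy problem has been studied in depth. We refer to \cite{BS} for existence with sources and sinks and to \cite{NoS} for uniqueness with bounded vorticity. Non-uniqueness with $L^p$ vorticity in the plane was obtained recently in \cite{Choi,Coi,HQSZ}. These works do not address the long-time dynamics.

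\item Ruelle and Takens \cite{RT} proposed that steadily driven viscous flows have strange attractors. Proving that they do is among the problems put forward by Yudovich in \cite{Yud03}. The classical theory gives global attractors and bounds on their dimension \cite{Temam}, but it does not describe the motion on them. To our knowledge, no strange attractor had been proved to exist for the autonomous Navier--Stokes equations in a planar domain.

\item The closest result we know is due to Vakulenko \cite{Vak}. He realizes prescribed structurally stable dynamics on locally attracting manifolds for the Oberbeck--Boussinesq system with a heat source. Theorem \ref{th-rough} uses neither a second field nor a volume source, and it describes all solutions. Universality results for the Euler equations on Riemannian manifolds of high dimension are proved in \cite{Tao,TdL}. Results such as \cite{OAI} concern the paths of particles in a forced flow, whereas here the velocity field itself evolves chaotically.

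\item Kolmogorov conjectured that the dimension of minimal attractors grows without bound with the Reynolds number, see \cite{Arnold}. Part (ii) gives flows whose only minimal attractor has arbitrarily large dimension. However the number and the radii of the holes depend on the target dynamics. We claim nothing for a preassigned family of holes, for the limit $\nu\to0$ with fixed data, or for the Euler equations.

\item Several ideas are borrowed. The realization of vector fields on the kernel of a tuned elliptic operator is due to Pol\'a\v cik \cite{Pol}. Localization by large potentials is used for that purpose in \cite{PR}, and high multiplicity is obtained by weak coupling in \cite{CdV}. Brinkman terms with positive drag are derived from small holes in \cite{CM,Allaire,DGR}, and we use the same method of oscillating test functions. The influence of a swirl on the first angular mode is known from \cite{HW,Maekawa}. Section \ref{sec-net} adapts the approximation of flows by neural networks \cite{FN}, and our Lyapunov functions are of hypocoercive type \cite{Villani}. The new steps are the homogenization with negative drag, the spectral construction for the Stokes operator, and the control of all large solutions along the successive limits.
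\end{itemize}

\section{Precise statements}

\subsection{Inertial manifolds with prescribed dynamics}

Let $B_\rho$ be the closed ball of radius $\rho$ in $\R^n$. We normalize dissipative vector fields by
\begin{equation}\label{X}
X\in C^\infty(\R^n;\R^n),\qquad X(y)=-y\ \text{ for }|y|\ge1.
\end{equation}
After a dilation, any smooth vector field on a compact set can be extended to such a field.

\begin{Theorem}\label{th-main}
Let $\Omega$ and $\nu>0$ be given. Let $X$ satisfy \eqref{X}, let $r\ge1$ be an integer and let $\delta>0$. There exist a steady configuration in $\Omega$, a number $\tau>0$, a $C^r$ embedding $\Psi:B_2\to\cX$ and a $C^r$ vector field $Y$ on $B_2$, pointing inward on $\partial B_2$, with the following properties.
\begin{enumerate}[(i)]
\item $\|Y-X\|_{C^r(B_2)}<\delta$.
\item If $y'=Y(y)$, then $u(t)=\Psi(y(t/\tau))$ solves \eqref{NS}.
\item There is $c>0$ such that every solution of \eqref{NS} with $u(0)\in\cX$ satisfies
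$$\dist_{L^2}\big(u(t),\Psi(B_2)\big)\le Ce^{-ct},$$
with $C$ uniform over bounded sets of initial data.
\end{enumerate}
\end{Theorem}

Thus $\Psi(B_2)$ is an inertial manifold, and the global attractor of \eqref{NS} is the image under $\Psi$ of the global attractor of $Y$. Every phenomenon which persists under $C^r$ perturbations of vector fields, such as a Lorenz attractor or a suspended solenoid, therefore occurs in \eqref{NS}. Theorem \ref{th-main} is proved in Section \ref{sec-proof}.

\subsection{Flows whose generic solution is chaotic}

\begin{Theorem}\label{th-chaos}
Let $\Omega$ and $\nu>0$ be given, and let $\Sigma$ be a compact connected manifold with a smooth transitive Anosov flow. There is a steady configuration in $\Omega$ for which the following holds.
\begin{enumerate}[(i)]
\item There is an attracting invariant manifold $\Lambda\subset\cX$, diffeomorphic to $\Sigma$, on which \eqref{NS} induces an Anosov flow orbit equivalent to the given one.
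\item Every solution converges either to $\Lambda$ or to one of finitely many unstable steady states.
\item The basin of $\Lambda$ is open and dense in $\cX$.
\end{enumerate}
\end{Theorem}

In particular the topological entropy is positive, and no steady or periodic solution is stable. Geodesic flows of compact hyperbolic manifolds give examples of every odd dimension larger than one. Theorem \ref{th-chaos} is proved in Section \ref{sec-chaos}.

\section{Limits of dissipative semiflows}

\subsection{A notion of convergence}

A \emph{system} on a real Hilbert space $E$ is a smooth map $S:(0,\infty)\times E\to E$ with $S(t)S(s)=S(t+s)$ and with two further properties. First, $S$ and each of its derivatives are bounded on $[t_0,t_1]\times\mathcal B$ whenever $0<t_0<t_1$ and $\mathcal B$ is bounded. Second, there is a bounded \emph{absorbing} set, that is, a set which contains $S(t)\mathcal B$ for each bounded $\mathcal B$ and all large $t$. We do not require $S(t)$ to tend to the identity as $t\to0$.

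A \emph{change of variables} is a smooth diffeomorphism which, together with its inverse, has all derivatives of order $\geq 0$ bounded on bounded sets.

\begin{Definition}\label{def-cv}
We write $S_k\leadsto S$ if there are Hilbert spaces $Z_k$, changes of variables $\Theta_k$ from $E\times Z_k$ onto the phase space of $S_k$, and numbers $\tau_k>0$, such that the systems $\tilde S_k(t)=\Theta_k^{-1}S_k(\tau_kt)\Theta_k$ satisfy:
\begin{enumerate}[(a)]
\item $\tilde S_k(t)(u,z)-(S(t)u,0)\to0$ in $C^r$ on $[t_0,t_1]\times\{\|(u,z)\|\le R\}$, for all $r$, $R$ and $0<t_0<t_1$;
\item a ball centred at $0$, with radius independent of $k$, is absorbing for $\tilde S_k$.
\end{enumerate}
\end{Definition}

By interpolation of derivatives along segments, (a) follows from the case $r=0$ together with bounds on all derivatives which are uniform in $k$.

\begin{Lemma}\label{lem-trans}
Assume $S_k\leadsto S$.
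\begin{enumerate}[(i)]
\item If $\mathcal B$ is absorbing for $S$ and $\epsilon>0$, the $\epsilon$-neighbourhood of $\mathcal B\times\{0\}$ is absorbing for $\tilde S_k$ when $k$ is large.
\item If $S_{k,l}\leadsto S_k$ as $l\to\infty$ for each $k$, then $S_{k,l(k)}\leadsto S$ for a suitable $l(k)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $R_0$ be the radius in (b). Choose $T$ such that $S(T)$ maps the ball of radius $R_0$ into $\mathcal B$. Then (i) follows from (a) and from $\tilde S_k(t)=\tilde S_k(T)\tilde S_k(t-T)$.

For (ii) use the maps $(u,z,z')\mapsto\Theta_{k,l}(\Theta_k(u,z),z')$ and the time factors $\tau_k\tau_{k,l}$. For fixed $k$, the resulting systems satisfy (a) and (b) with limit $\tilde S_k$. Choose $l(k)$ so that the error in (a) is at most $1/k$ for $r=R=t_1=1/t_0=k+1$. By (i) we can also arrange that the ball of radius $R_0+1$ is absorbing.
\end{proof}

The next result is a version of Hadamard's graph transform. It is proved in the appendix.

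\begin{Proposition}\label{prop-man}
Let $\Phi$ be the flow of a field $X$ satisfying \eqref{X}, and assume $S_k\leadsto\Phi$. Fix $r\ge1$. For large $k$ there are $C^r$ maps $h_k:B_2\to Z_k$ and $Y_k:B_2\to\R^n$, with $Y_k\to X$ in $C^r$, such that the following holds. The graph of $h_k$ lies in the range of $\tilde S_k(1)$ and is positively invariant. The motion on it is given by $y'=Y_k(y)$. It attracts bounded sets exponentially.
\end{Proposition}

\subsection{Equations of Navier--Stokes type}

A \emph{model} with bound $K$ is a triple $(\cV,a,f)$. Here $\cV$ is a closed subspace of $V$, with an equivalent Hilbert norm $\|w\|_\cV\ge\|\nabla w\|$. The bilinear form $a$ and the linear form $f$ satisfy
$$|a(w,v)|\le K\|w\|_\cV\|v\|_\cV,\qquad a(w,w)\ge K^{-1}\|w\|_\cV^2-K\|w\|^2,\qquad\|f\|_{\cV'}\le K.$$
For $w_0\in H$, the usual two-dimensional theory gives a unique global solution $S(t)w_0=w(t)$, in $L^\infty_{loc}(H)\cap L^2_{loc}(\cV)$, of
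\begin{equation}\label{weak}
(w(t),v)+\int_0^t\big(a(w,v)+b(w,w,v)-f(v)\big)\,ds=(w_0,v)\qquad\text{for all }v\in\cV.
\end{equation}
Its initial value is the orthogonal projection of $w_0$ onto the closure of $\cV$ in $H$. For instance, \eqref{brink} is the model with $\cV=V(\cO)$ and $a(w,v)=(\nabla w,\nabla v)+(Mw,v)$.

\begin{Definition}\label{def-model}
Models $(\cV_k,a_k,f_k)$ converge to $(\cV,a,f)$ if they have a common bound and satisfy the two conditions below. In these conditions $w_k\in\cV_k$ is any sequence, or subsequence, with $\|w_k\|_{\cV_k}$ bounded and $w_k\wk w$ in $V$.
\begin{enumerate}
\item[(M1)] $w\in\cV$ and $\liminf a_k(w_k,w_k)\ge a(w,w)$.
\item[(M2)] For each $v$ in a dense subset of $\cV$ there are $v_k\in\cV_k$, with $\|v_k\|_{\cV_k}$ bounded and $v_k\wk v$, such that $f_k(v_k)\to f(v)$ and $a_k(w_k,v_k)\to a(w,v)$ for all such $w_k$.
\end{enumerate}
\end{Definition}

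A constant sequence converges to itself. Our forms will not be positive, so absorbing sets have to come from the nonlinear transfer of energy.

\begin{Definition}
A model is dissipative if there are $v^1,\dots,v^q\in\cV$ and a homogeneous cubic polynomial $J(w)$ in the variables $(w,v^1),\dots,(w,v^q)$ such that
\begin{equation}\label{D}
a(w,w)\|w\|^2+b(w,w,J'(w))>0\qquad\text{for all }w\in\cV\setminus\{0\}.
\end{equation}
Here $J'(w)\in\operatorname{span}(v^1,\dots,v^q)$ is the gradient of $J$ in $H$.
\end{Definition}

\begin{Proposition}\label{prop-cv}
The semiflow of a dissipative model is a system on $H$. If a sequence of models converges to a dissipative model, then its terms are dissipative for large $k$, and $S_k\leadsto S$.
\end{Proposition}

\begin{proof}
We take $Z_k=\{0\}$, $\Theta_k=\mathrm{Id}$ and $\tau_k=1$.

\paragraph{Step 1. Bounds on the derivatives.}
Let $A$ be the operator associated with $a$. We have $S(\lambda)w_0=w(1)$, where
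$$w'+\lambda\big(Aw+B(w,w)-f\big)=0.$$
Set $\cW=L^2(0,1;\cV)\cap H^1(0,1;\cV')$, which embeds in $C([0,1];H)$. For $\lambda\in[t_0,t_1]$ and $\|w_0\|\le R$, the energy estimate bounds $\|w\|_\cW$. By \eqref{lady}, $B$ is a bounded bilinear map from $\cW\times\cW$ to $L^2(0,1;\cV')$. Moreover $|b(\varphi,w,\varphi)|\le C\|\nabla w\|\|\varphi\|\|\nabla\varphi\|$. By Gronwall's lemma, the linearized Cauchy problem therefore has a bounded solution operator from $H\times L^2(0,1;\cV')$ to $\cW$.

By the implicit function theorem, $(\lambda,w_0)\mapsto w\in\cW$ is smooth. Differentiating the equation repeatedly, we bound each derivative in terms of its order and of $K,R,t_0,t_1,\Omega$ only.

\paragraph{Step 2. Uniform convergence.}
Let $w_{0,k}\wk w_0$ in $H$ and $w_k(t)=S_k(t)w_{0,k}$. By Step 1, $\|\partial_tw_k\|$ is bounded on each interval $[t_0,t_1]$. Since $a_k(w_k,w_k)=f_k(w_k)-(\partial_tw_k,w_k)$, so is $\|w_k(t)\|_{\cV_k}$. By Ascoli's theorem a subsequence converges in $H$, locally uniformly in $t>0$. It also converges weakly in $V$ for each $t>0$. By (M1) the limit belongs to $L^\infty(0,t_1;H)\cap L^2(0,t_1;\cV)$.

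Test \eqref{weak} with the fields $v_k$ of (M2). The integrands converge for each $s>0$ and are bounded in $L^2(0,t_1)$. Hence the limit solves \eqref{weak}, and it equals $S(t)w_0$. The same argument for the constant sequence gives $S(t)w_{0,k}\to S(t)w_0$, locally uniformly in $t>0$. Balls of $H$ are weakly compact, so (a) holds for $r=0$. By Step 1 it holds for all $r$.

\paragraph{Step 3. Stability of \eqref{D}.}
Let $v_k^i\in\cV_k$ be bounded in $\cV_k$, with $v^i_k\wk v^i$. Define $J_k$ by substituting $v_k^i$ for $v^i$. We claim that, for some $c>0$ and all large $k$,
\begin{equation}\label{Dk}
a_k(w,w)\|w\|^2+b(w,w,J_k'(w))\ge c\|w\|_{\cV_k}^2\|w\|^2\qquad\text{on }\cV_k.
\end{equation}
If not, there are $w_k$ with $\|w_k\|=1$ for which the left side is at most $o(1)\|w_k\|^2_{\cV_k}$, along a subsequence. That side is at least $K^{-1}\|w_k\|_{\cV_k}^2-K-C\|w_k\|_{\cV_k}$, so $w_k$ is bounded in $\cV_k$. A weak limit $w$ has $\|w\|=1$. By (M1) and the weak continuity of $b$, it violates \eqref{D}.

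Applied to the constant sequence, the claim shows that the $v^i$ can be taken in the dense set of (M2). The required $v_k^i$ then exist, and \eqref{Dk} follows.

\paragraph{Step 4. Absorbing ball.}
Let $\cL(w)=\frac12\|w\|^2+J_k(w)/\|w\|^2$, so that $\cL(w)=\frac12\|w\|^2+O(\|w\|)$. Its gradient is $w+J_k'(w)/\|w\|^2-2J_k(w)w/\|w\|^4$. Since $b(w,w,w)=0$, along a solution with $\|w\|\ge1$ we get
$$\frac{d\cL}{dt}\le-a_k(w,w)-\frac{b(w,w,J_k'(w))}{\|w\|^2}+C\|w\|_{\cV_k}+C\frac{\|w\|_{\cV_k}^2}{\|w\|}.$$
By \eqref{Dk}, this is at most $-\frac c2\|w\|^2_{\cV_k}$ as soon as $\|w\|$ exceeds a constant independent of $k$. This proves (b). The constant sequence gives the first assertion.
\end{proof}

\section{From sources and sinks to the Brinkman system}\label{sec-hom}

Consider a steady configuration, and a smooth divergence free field $U$ on $\overline\cF$ with trace $u_b$. Recall that $u\cdot\nabla u=\omega_uu^\perp+\nabla|u|^2/2$. Hence $u=U+w$ solves \eqref{NS} exactly when $w$ solves the model with $\cV=V(\cF)$ and
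\begin{equation}\label{af}
\begin{aligned}
a(w,v)&=\int_\cF\omega_w\omega_v+(\omega_wU^\perp+\omega_Uw^\perp)\cdot v,\\
f(v)&=-\int_\cF\big(\omega_U\omega_v+\omega_UU^\perp\cdot v\big).
\end{aligned}
\end{equation}

\subsection{Homogenization with a drag of arbitrary sign}

\begin{Proposition}\label{prop-hom}
Let $\alpha$, $\beta$ and $f$ be smooth on $\overline\Omega$. The Brinkman model on $\Omega$ with $Mw=\alpha w+\beta w^\perp$ and force $f$ is a limit of models \eqref{af} of steady configurations.
\end{Proposition}

\begin{proof}
On $V$ we have $(w^\perp,v)=0$, because $w^\perp$ is a gradient. We may thus subtract a constant from $\beta$ and assume $\beta<0$ on $\overline\Omega$. Define smooth functions $\mu>0$ and $\vartheta\in(0,\pi)$, and a smooth field $q$, by
\begin{equation}\label{param}
\pi\mu=-\beta,\qquad \pi\mu\cot\vartheta=\alpha,\qquad \pi\mu(\cot\vartheta+i)q=f+2\pi\nabla^\perp\mu.
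\end{equation}

\paragraph{Step 1. The configuration.}
For small $h>0$, let $(Q_j)_{j\in\cI}$ be the closed squares of the grid $h\mathbb Z^2$ which lie in $\Omega$, and let $x_j$ be their centres. Set
$$R=h/8,\qquad\kappa_j=h^2\mu(x_j)/4,\qquad L_j=\vartheta(x_j)/\kappa_j,\qquad\rho_j=Re^{-L_j}.$$
The hole $\cS^j$ is the disc of centre $x_j$ and radius $\rho_j$. In $Q_j$ we use polar coordinates about $x_j$ and the variable $s=\log(r/\rho_j)$. A dot above a letter denotes $d/ds$. For a function $\varphi(s)\in\R^2$ put
$$E_j[\varphi]=\nabla^\perp\big(\varphi(s)\cdot(x-x_j)^\perp\big)=\varphi+(\dot\varphi\cdot e_\theta)e_\theta.$$
This field has mean $\varphi+\dot\varphi/2$ on circles, and its vorticity is $(2\dot\varphi+\ddot\varphi)\cdot e_\theta/r$.

Split $\cI$ into two nonempty sets $\cI^\pm$, and set $m_j=\pm h^{10}/\#\cI^\pm$ on $\cI^\pm$. Let $\eta$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We take $U=U^1+U^2+U^3$, where
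\begin{gather*}
U^1=\sum_j4\kappa_j\eta(r/R)\frac{e_\theta}r,\qquad U^2=\sum_jE_j\big[\eta(2s/L_j)q(x_j)\big],\\
U^3=\sum_jm_j\frac{x-x_j}{|x-x_j|^2}-\ell.
\end{gather*}
Here $\ell$ is smooth and divergence free on $\overline\Omega$, and is chosen so that $U^3=0$ on $\partial\Omega$. The trace to be lifted has zero flux and $C^3$ norm $O(h^6)$, so we can take $\|\ell\|_{C^1}=O(h^6)$.

On $\partial\cS^j$ we have $U\cdot e_r=m_j/\rho_j+O(1)$, and $\min_j|m_j|/\rho_j\to\infty$. Hence $u_b=U|_{\partial\cF}$ defines a steady configuration. Let $a_h$ and $f_h$ be the forms \eqref{af}.

\paragraph{Step 2. Negligible terms.}
For $v\in V(\cF)$, Poincar\'e's inequality in the variable $s$ bounds the $L^2$ norm of $v/|x-x_j|$ by $Ch^{-2}$ times that of $\nabla v$, on any disc centred at $x_j$. Therefore
$$\||U^1|v\|\le C\|\nabla v\|,\qquad\||U^3|v\|\le Ch^6\|\nabla v\|.$$
In $\cF$, the vorticity of $U^3$ is $O(h^6)$. The vorticity $\omega^1$ of $U^1$ is bounded and supported in the rings $R\le r\le2R$. Its integral over the $j$-th ring is $-8\pi\kappa_j$, so $\omega^1\wk-2\pi\mu$ in $L^2$. The field $\omega^1(U^1)^\perp$ is a gradient. Finally $U^2$ is bounded in $V$, because $\sum_j1/L_j\le C$. It vanishes on the boundary of each square, so it tends to $0$ in $L^2$ and in $L^4$.

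For $w\in V$ and $v\in V(\cF)$ set
$$a^0_h(w,v)=\int_\cF\omega_w\omega_v+\big(\omega_w(U^1)^\perp+\omega^1w^\perp\big)\cdot v.$$
These forms are uniformly bounded. The preceding estimates and \eqref{lady} give
\begin{equation}\label{reduce}
a_h=a_h^0+o(1),\qquad f_h(v)=-(\omega^1,\omega_v)-a^0_h(U^2,v)+o(1)\|\nabla v\|,
\end{equation}
where the first error is measured in the norm of bilinear forms.

\paragraph{Step 3. Reduction to one variable.}
Let $\Pi$ be the orthogonal projection of $L^2(\Omega)$ which keeps the angular modes $\pm1$ in each annulus $\rho_j<r<R$, and gives zero elsewhere. If $F$ is Lipschitz then $\Pi F=O(h)$. Hence $\Pi\to0$ strongly.

Let $W_j(s)$ and $V_j(s)$, for $0\le s\le L_j$, be the means of $w$ and $v$ on circles about $x_j$. Only the modes $\pm1$ of the stream function of $w$ contribute to $W_j$ or to $\Pi\omega_w$. These modes give a field of the form $E_j[\varphi]$. It follows that
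$$\Pi\omega_w=2\dot W_j\cdot e_\theta/r,\qquad\|\Pi\omega_w\|^2=4\pi\sum_j\int_0^{L_j}|\dot W_j|^2\,ds.$$
We now compute $\int\omega_w(U^1)^\perp\cdot v$. For $r>R$ we have $U^1=O(h)$. For $r<R$ we have $(U^1)^\perp=-4\kappa_je_r/r$. There we may replace $v$ by $V_j$, with an error $O(h^2)\|\nabla w\|\|\nabla v\|$, by Wirtinger's inequality. Since $\int_0^{2\pi}(\dot W_j\cdot e_\theta)(V_j\cdot e_r)\,d\theta=\pi\dot W_j\cdot iV_j$, we obtain
\begin{equation}\label{key}
\begin{aligned}
a_h^0(w,v)={}&\big((1-\Pi)\omega_w,(1-\Pi)\omega_v\big)+(\omega^1w^\perp,v)\\
&+4\pi\sum_j\int_0^{L_j}\dot W_j\cdot(\dot V_j-2i\kappa_jV_j)\,ds+O(h)\|\nabla w\|\|\nabla v\|.
\end{aligned}
\end{equation}
We shall also use the scaled trace and Poincar\'e inequalities, in the form
\begin{equation}\label{trace}
\sum_j\|w-W_j(L_j)\|_{L^2(Q_j)}^2\le Ch^2\|\nabla w\|^2.
\end{equation}

\paragraph{Step 4. Lower bounds.}
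Suppose $W(0)=0$ and $0<\kappa L<\pi$. With $Y=e^{-i\kappa s}W$ we have
\begin{equation}\label{cot}
\begin{aligned}
\int_0^L\dot W\cdot(\dot W-2i\kappa W)&=\int_0^L\big(|\dot Y|^2-\kappa^2|Y|^2\big)\\
&=\kappa\cot(\kappa L)|W(L)|^2+\int_0^L|\dot Y-\kappa\cot(\kappa s)Y|^2.
\end{aligned}
\end{equation}
Choose $\epsilon>0$ with $\max\vartheta<(1-\epsilon)\pi$, and apply \eqref{cot} with $\kappa=\kappa_j/(1-\epsilon)$. For $w\in V(\cF)$, \eqref{key} then gives
$$a_h^0(w,w)\ge(\epsilon-Ch)\|\nabla w\|^2-C\sum_jh^2|W_j(L_j)|^2.$$
By \eqref{trace} and \eqref{reduce}, the models have a common bound.

Now apply \eqref{cot} with $\kappa=\kappa_j$. By \eqref{param},
$$a_h^0(w,w)\ge\|(1-\Pi)\omega_w\|^2+\sum_jh^2\alpha(x_j)|W_j(L_j)|^2-Ch\|\nabla w\|^2.$$
If $w_h\wk w$ in $V$, then $(1-\Pi)\omega_{w_h}\wk\omega_w$, and the sum tends to $\int\alpha|w|^2$ by \eqref{trace}. This proves (M1).

\paragraph{Step 5. Test functions.}
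Let $v\in V$ be smooth with compact support, and set
$$V_j^*(s)=\frac{e^{2i\kappa_js}-1}{e^{2i\vartheta(x_j)}-1}\,v(x_j).$$
The expression which appears in \eqref{key} is constant for this profile:
\begin{equation}\label{adj}
\dot V_j^*-2i\kappa_jV_j^*=\kappa_j(\cot\vartheta(x_j)-i)\,v(x_j).
\end{equation}
Choose a smooth $\varphi_j$ equal to $0$ for $s\le0$, to $V_j^*$ on $[1,L_j-1]$, and to $v(x_j)$ for $s\ge L_j$. On the two remaining unit intervals we can ensure $|\varphi_j-V_j^*|+|\dot\varphi_j|+|\ddot\varphi_j|\le Ch^2$. Let $\psi_j=O(r^2)$ be the stream function of $v-v(x_j)$ which vanishes at $x_j$. Then
$$v_h=v+\sum_jE_j[\varphi_j-v(x_j)]-\sum_j\nabla^\perp\big(\eta(r/\rho_j)\psi_j\big)$$
belongs to $V(\cF)$, and it equals $v$ outside the discs $r<R$.

The $j$-th term of the last sum is $O(\rho_j)$ in $H^1\cap L^\infty$. Hence $(1-\Pi)\omega_{v_h}\to\omega_v$ in $L^2$. Recall that $\dot V_j^*=O(h^2)$, $\ddot V_j^*=O(h^4)$ and $L_j=O(h^{-2})$, that there are $O(h^{-2})$ holes, and that $\Pi\omega_v\to0$. The means $V_j$ of $v_h$ therefore satisfy $V_j-V_j^*=O(h)$ and
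$$\sum_j\int_0^{L_j}|\dot V_j^*|^2\le C,\qquad\sum_j\int_0^{L_j}\big(|\dot V_j-\dot V_j^*|^2+\kappa_j^2|V_j-V_j^*|^2\big)\to0.$$
In particular $v_h$ is bounded in $V$ and $v_h\wk v$.

Let $w_h\wk w$ in $V$. By \eqref{key} and \eqref{adj},
\begin{align*}
a_h^0(w_h,v_h)={}&(\omega_w,\omega_v)-2\pi(\mu w^\perp,v)+o(1)\\
&+\sum_jh^2\pi\mu(x_j)\big[(\cot\vartheta(x_j)+i)(W_j(L_j)-W_j(0))\big]\cdot v(x_j).
\end{align*}
If $w_h\in V(\cF)$, then $W_j(0)=0$. By \eqref{trace} and \eqref{param}, the limit is
$$(\omega_w,\omega_v)+\big(\pi\mu(\cot\vartheta-i)w,v\big)=(\nabla w,\nabla v)+(\alpha w+\beta w^\perp,v).$$
If $w_h=U^2$, then $w=0$, $W_j(L_j)=0$ and $W_j(0)=q(x_j)$. By \eqref{reduce} and \eqref{param},
$$f_h(v_h)\to2\pi(\mu,\omega_v)+\big(\pi\mu(\cot\vartheta+i)q,v\big)=(f,v).$$
This proves (M2).
\end{proof}

\subsection{General matrices and subdomains}

From now on we fix a circular annulus $\cA$ whose closure lies in $\Omega$.

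\begin{Proposition}\label{prop-mat}
Every Brinkman model on $\cA$ is a limit of Brinkman models on $\Omega$. Every Brinkman model on $\Omega$ is a limit of Brinkman models on $\Omega$ with $Mw=\alpha w+\beta w^\perp$.
\end{Proposition}

\begin{proof}
For the first claim, extend $M$ and $f$ smoothly to $\overline\Omega$. Let $\varrho\ge0$ be smooth and vanish exactly on $\overline\cA$. Use the matrix $M+k\varrho\,\mathrm{Id}$ and the squared norm $\|\nabla w\|^2+k\int\varrho|w|^2$. Then (M1) is clear, and (M2) holds with $v_k=v$.

For the second claim, write $Mw=M^sw+\beta w^\perp$ with $M^s$ symmetric. Let $n_1,n_2,n_3$ be unit vectors at mutual angles $2\pi/3$. The matrices $n_l^\perp\otimes n_l^\perp$ form a basis of the symmetric matrices, and their sum is $\frac32\mathrm{Id}$. For a large constant $\alpha_0$ there are thus smooth functions $p_l$ with
$$M^s=\alpha_0\,\mathrm{Id}-\tfrac12\sum_lp_l^2\,n_l^\perp\otimes n_l^\perp.$$
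We keep $\beta$ and $f$, and we take $\alpha_k=\alpha_0+k\sum_lp_l\cos(kn_l\cdot x)$. An integration by parts gives $|(\alpha_kw,v)|\le C(\|w\|\|\nabla v\|+\|\nabla w\|\|v\|)$. Hence the models have a common bound.

For smooth $v\in V$ with compact support, let
$$v_k=v-k^{-2}\nabla^\perp\sum_lp_l\,(v\cdot n_l^\perp)\sin(kn_l\cdot x).$$
Then $v_k\wk v$ in $V$, and
$$-\Delta v_k+\alpha_kv_k=\nabla\sum_lp_l\,(v\cdot n_l)\sin(kn_l\cdot x)-\Delta v+M^sv+F_k.$$
Here $F_k$ is a sum of bounded oscillating terms of frequency of order $k$ and of terms which are $O(1/k)$, so $F_k\wk0$ in $L^2$. Weakly convergent sequences in $V$ converge strongly in $H$, and (M2) follows.

Let $a_k^s$ and $a^s$ be the symmetric parts of the forms. They also satisfy the convergence in (M2). Expanding $a^s_k(w_k-v_k,w_k-v_k)\ge-K\|w_k-v_k\|^2$, we find
$$\liminf a_k(w_k,w_k)\ge2a^s(w,v)-a^s(v,v)-K\|w-v\|^2.$$
Letting $v\to w$ in $V$ gives (M1).
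\end{proof}

\section{From the Brinkman system to networks}

In this section polar coordinates are centred at the centre of $\cA$. We call $M$ \emph{radial} if
$$M=M_r(r)\,e_r\otimes e_r+M_\theta(r)\,e_\theta\otimes e_\theta.$$
The form $a(w,v)=(\nabla w,\nabla v)+(Mw,v)$ is then symmetric and invariant under rotations and reflections. It splits into angular sectors. The sector $0$ consists of the fields $w_\theta(r)e_\theta$. The sector $m\ge1$ consists of two equivalent orthogonal copies, $\nabla^\perp(\psi(r)\cos m\theta)$ and $\nabla^\perp(\psi(r)\sin m\theta)$, with $\psi\in H^2_0$.

The profile $\psi$ of an eigenfunction solves a regular linear equation of order four. It thus vanishes to order exactly $2$ or $3$ at the inner radius.

\subsection{One neutral cell}

\begin{Lemma}\label{lem-cell}
Let $m_0\ge1$. Any concentric subannulus of $\cA$ contains a concentric annulus $\cA'$ with a radial $M$ such that $a\ge0$ on $V(\cA')$, and such that the kernel of $a$ is spanned by $\nabla^\perp(\psi\cos m\theta)$ and $\nabla^\perp(\psi\sin m\theta)$ for one profile $\psi$ and one $m\ge m_0$. For $y\ne0$ in this kernel, $B(y,y)$ is nonzero on $V(\cA')$.
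\end{Lemma}

\begin{proof}
Let $\cA'$ have small width $\epsilon$, and let $\lambda$ be the minimum of $\|\nabla w\|^2/\|w_r\|^2$ on $V(\cA')$. A test field supported in a disc of diameter $\epsilon$ gives $\lambda\le C\epsilon^{-2}$. In the sectors $m<m_0$, two applications of Poincar\'e's inequality give $\|w_r\|\le Cm_0\epsilon^2\|\nabla w\|$. For $M=-\lambda e_r\otimes e_r$ and small $\epsilon$, the form is therefore nonnegative, has a nontrivial kernel, and is positive definite in the sectors $m<m_0$.

Among the radial $M$ with these three properties, choose one whose kernel has minimal dimension. Every radial $M_1$ induces a multiple of the scalar product on this kernel. Otherwise, by first order perturbation theory, the lowest eigenvalue for $M+tM_1$ would have smaller multiplicity for small $t>0$. Subtracting this eigenvalue times $\mathrm{Id}$ would contradict minimality.

Consequently two normalized kernel elements, with data $(m,\psi)$ and $(\tilde m,\tilde\psi)$, satisfy $m^2\psi^2=\tilde m^2\tilde\psi^2$ and $\psi'^2=\tilde\psi'^2$. On an interval where $\psi\psi'\neq0$ this gives $m=\tilde m$ and $\tilde\psi=\pm\psi$. The last identity extends to all radii by uniqueness for the differential equation.

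For the last claim we may take $y=\nabla^\perp(\psi\cos m\theta)$. Its vorticity is $\varpi\cos m\theta$, with $\varpi=\psi''+\psi'/r-m^2\psi/r^2$. If $B(y,y)=0$, then $y\cdot\nabla\omega_y=0$, that is $\psi\varpi'=\psi'\varpi$. Near the inner radius, $\varpi$ is then a constant multiple of $\psi$. This is a second order equation with zero Cauchy data, so $\psi=0$ there, which is impossible.
\end{proof}

\subsection{Many neutral cells with arbitrary couplings}

Suppose that $a\ge0$ has kernel $\cK$ and that $b$ vanishes on $\cK^3$. Let $P$ be the orthogonal projection of $H$ onto $\cK$. For $y\in\cK$ we define $\chi(y)\perp\cK$ and $G(y)\in\cK$ by
$$a(\chi(y),v)=b(y,y,v)\ \text{ for all }v,\qquad G(y)=P\big(B(y,\chi(y))+B(\chi(y),y)\big).$$
The fields $y$ and $\chi(y)$ are smooth up to the boundary. The map $\chi$ is quadratic and $G$ is cubic. By \eqref{lady},
\begin{equation}\label{Gy}
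(G(y),y)=-b(y,y,\chi(y))=-a(\chi(y),\chi(y)).
\end{equation}

\begin{Lemma}\label{lem-ker}
Let $N\ge1$. There is a sequence of radial $M_k$ on $\cA$ whose forms are nonnegative on $V(\cA)$, have kernels $\cK_k$ of dimension $2N$, and satisfy the following.
\begin{enumerate}[(i)]
\item The form $b$ vanishes on $\cK_k^3$.
\item Every endomorphism of $\cK_k$ is of the form $y\mapsto P(M'y)$ for some smooth matrix field $M'$.
\item $(G_k(y),y)<0$ for $y\ne0$. In suitable linear coordinates $\xi\in(\R^2)^N$ on $\cK_k$, the maps $G_k$ converge to $\xi\mapsto(-|\xi_j|^2\xi_j)_j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Lemma \ref{lem-cell} there are concentric cells $\cA_1,\dots,\cA_N$, with disjoint closures in $\cA$, whose wavenumbers satisfy $m_{j+1}\ge4m_j$. Let $M_0$ be a radial field on $\cA$ which extends their matrices. Let $\varrho(r)\ge0$ be smooth and vanish exactly on the closed cells. Let $\eta_j(r)$ be smooth, equal to $1$ on $\cA_j$ and to $0$ on the other cells. For $t\in\R^N$ consider
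$$M_0+\Big(k\varrho+\sum_jt_j\eta_j\Big)\mathrm{Id}.$$

\paragraph{Step 1. The kernel.}
By the min-max principle and the compactness of $V\subset H$, each eigenvalue converges as $k\to\infty$ to the corresponding eigenvalue of the decoupled form on $\bigoplus_jV(\cA_j)$. The same holds in each sector. The eigenvalues are uniformly Lipschitz in $t$, so the convergence is uniform on a small cube about $t=0$. On this cube, the decoupled form has the double eigenvalue $t_j$ in the sector $m_j$, and all its other eigenvalues exceed some $2c_0>\max_j|t_j|$.

Let $\lambda_j^k(t)$ be the lowest eigenvalue in the sector $m_j$. The map $t\mapsto t-\lambda^k(t)$ tends to zero uniformly. By Brouwer's theorem it has a fixed point $t^k$, and $t^k\to0$. This defines $M_k$. Its form has at least $2N$ zero eigenvalues, and its $(2N+1)$-th eigenvalue exceeds $c_0$. It is therefore nonnegative, and its kernel has dimension $2N$.

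The complexified kernel has the basis
$$\phi_m=\nabla^\perp(\psi_me^{im\theta})=\Big(-\frac{im}r\psi_m\,e_r+\psi_m'\,e_\theta\Big)e^{im\theta},\qquad m\in\{\pm m_1,\dots,\pm m_N\},$$
with $\psi_{-m}=\psi_m$ real. No three of these wavenumbers add up to zero, which gives (i).

\paragraph{Step 2. The cubic term.}
Normalized kernel elements are bounded for the squared norm $\|\nabla w\|^2+k\int\varrho|w|^2$. Their weak limits thus belong to $\bigoplus_jV(\cA_j)$ and solve the decoupled equation. After a choice of signs, the normalized $\phi_m$ converge weakly in $V$ to the modes of the cells.

Because of the spectral gap $c_0$, the fields $\chi_k(y)$ are bounded in the same norm when $y$ has fixed coordinates. For the same reason as before they converge weakly to their decoupled counterparts. By the weak continuity of $b$, $G_k$ converges to the direct sum of the cubic maps of the cells.

Each of these cubic maps acts on $\R^2$ and commutes with $O(2)$. It is thus equal to $-g_j|\xi_j|^2\xi_j$ for some real $g_j$. By \eqref{Gy} and Lemma \ref{lem-cell}, $g_j>0$. Rescaling $\xi_j$ gives (iii) for large $k$.

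\paragraph{Step 3. The couplings.}
By duality, (ii) amounts to showing that
$$\sum_{m,l}c_{ml}\,\phi_m(x)\otimes\phi_l(x)=0\quad\text{for all }x\in\cA$$
implies $c_{ml}=0$ for all $m,l$. We write this identity in the polar frame and separate the frequencies $m+l$. Since $m_{j+1}\ge4m_j$, a nonzero value of $m+l$ determines the unordered pair $\{m,l\}$. This gives $c_{mm}=0$.

If $|m|\ne|l|$, it gives $c_{ml}\phi_m\otimes\phi_l+c_{lm}\phi_l\otimes\phi_m=0$. The determinant of $(\phi_m,\phi_l)$ is a nonzero multiple of $m\psi_m\psi_l'-l\psi_l\psi_m'$. This function is nonzero near the inner radius, because the orders of vanishing are $2$ or $3$ and $m/l\notin\{2/3,1,3/2\}$. Hence $c_{ml}=c_{lm}=0$.

At frequency zero, the $\theta\theta$ and $r\theta$ entries give
$$\sum_{m>0}(c_{m,-m}+c_{-m,m})\psi_m'^2=0,\qquad\sum_{m>0}m(c_{m,-m}-c_{-m,m})\psi_m\psi_m'=0.$$
Each of the families $(\psi_m'^2)_{m>0}$ and $(\psi_m\psi_m')_{m>0}$ converges in $L^1$ to a family of nonzero functions with disjoint supports. Both are therefore linearly independent for large $k$, and (ii) follows.
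\end{proof}

\subsection{Global reduction to the kernel}

\begin{Proposition}\label{prop-red}
For every network \eqref{net} there are dissipative Brinkman models on $\cA$ whose semiflows converge to the flow of the network, in the sense of Definition \ref{def-cv}.
\end{Proposition}

\begin{proof}
By Lemma \ref{lem-ker}(iii), the flows of $\xi'=G_k(\xi)+D\xi+d$ converge to the flow of \eqref{net}. Indeed (a) is clear, and (b) follows from $G_k(\xi)\cdot\xi\le-c|\xi|^4$. By Lemma \ref{lem-trans} we may fix a large $k$, and we drop it from the notation.

View $d$ as an element of $\cK$, and choose $M'$ with $PM'=-D$ on $\cK$. We consider the Brinkman model with matrix $M+\eps^2M'$ and force $\eps^3d$, namely
\begin{equation}\label{weps}
w'+Aw+B(w,w)=\eps^3d-\eps^2M'w.
\end{equation}
Here $A$ and $a$ are associated with $M$. We write $w_1=w-Pw$, so that $a(w,w)\ge c\|\nabla w_1\|^2$.

\paragraph{Step 1. A Lyapunov function.}
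Let $J(w)=(w,\chi(Pw))$. Its gradient $J'(w)$ is the sum of $\chi(Pw)$ and of an element of $\cK$ of size $O(\|w\|\|w_1\|)$. It lies in a fixed finite-dimensional space of smooth fields, and $|b(u,u',v)|\le\|u\|\|u'\|\|\nabla v\|_{L^\infty}$. Hence \eqref{Gy} and Lemma \ref{lem-ker}(iii) give
\begin{equation}\label{Jest}
b(w,w,J'(w))\ge c\|w\|^4-C\|w_1\|\|w\|^3,\qquad|a(w,J'(w))|\le C\|w_1\|\|w\|^2.
\end{equation}
For a small fixed $\gamma>0$ it follows that $a(w,w)\|w\|^2+\gamma b(w,w,J'(w))\ge c\gamma\|w\|^4/2$. The model \eqref{weps} is therefore dissipative when $\eps$ is small.

Now set
$$\cL=\frac12\|w\|^2+\frac{\gamma J(w)}{1+\|w\|^2},\qquad\mathcal R=\frac{\|w\|^2}{(1+\|w\|^2)^{1/2}}.$$
For small $\gamma$, $\cL$ is comparable to $\|w\|^2$. Its gradient is $\lambda w+\gamma J'(w)/(1+\|w\|^2)$ for a scalar $\lambda\in[\frac12,2]$. Using \eqref{Jest}, and decreasing $\gamma$ if necessary, we obtain
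\begin{align*}
\frac{d\cL}{dt}&\le-c\|w_1\|^2-c\gamma\mathcal R^2+C\gamma\|w_1\|\mathcal R+C(\eps^2\|w\|^2+\eps^3\|w\|)\\
&\le-\frac{c\gamma}2\mathcal R^2+C(\eps^2\|w\|^2+\eps^3\|w\|).
\end{align*}
Since $2\mathcal R^2\ge\min(\|w\|^2,\|w\|^4)$, a ball $\|w\|\le C\eps$ is absorbing.

Next, $b(w,w,w_1)=b(w,Pw,w_1)=O(\|w\|^2\|w_1\|)$. In the ball just found we thus have $\frac d{dt}\|w_1\|^2+c\|w_1\|^2\le C\eps^2\|w_1\|$. We conclude that
\begin{equation}\label{abs}
\{\|w\|\le C\eps,\ \|w_1\|\le C\eps^2\}\quad\text{is absorbing.}
\end{equation}

\paragraph{Step 2. Convergence.}
Let $Z$ be the orthogonal complement of $\cK$ in $H$. We use the time factor $\eps^{-2}$ and the change of variables
$$w=\eps y+\eps^2\big(z-\chi(y)\big),\qquad(y,z)\in\cK\times Z.$$
Then (b) follows from \eqref{abs}. Put $\tilde z=z-\chi(y)$ and
$$F=B(y,\tilde z)+B(\tilde z,y)+\eps B(\tilde z,\tilde z)+M'(y+\eps\tilde z).$$
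Equation \eqref{weps} becomes
$$y'=d-PF,\qquad\eps^2z'+Az=-\eps(1-P)F+\eps^2\chi'(y)y'.$$
As long as $\|y\|+\|z\|$ is bounded, \eqref{lady} gives $\|F\|_{V(\cA)'}\le C(1+\|\nabla z\|)$. The energy estimate for $z$ then yields
\begin{equation}\label{slow}
\|z(t)\|\le e^{-ct/\eps^2}\|z(0)\|+C\eps,\qquad y'=G(y)+Dy+d+O(\|z\|+\eps).
\end{equation}
By Gronwall's lemma and a continuity argument, (a) holds for $r=0$.

It remains to bound the derivatives. Write the solution at time $\lambda$ as the solution at time $1$ of the equations with vector field multiplied by $\lambda$. The proof of \eqref{slow} uses no cancellation in the nonlinear term. It therefore applies when $z(0)$ lies in a complex ball and $(\lambda,y(0))$ lies in a small complex neighbourhood of a compact subset of $(0,\infty)\times\cK$. These complex solutions exist and are holomorphic in $(\lambda,y(0),z(0))$: as $\|w\|=O(\eps)$, they are obtained by contraction in the space $\cW$ on successive unit intervals of the original time. They are bounded uniformly in $\eps$, and Cauchy's estimates give the required bounds.
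\end{proof}

\section{From networks to arbitrary vector fields}\label{sec-net}

\begin{Proposition}\label{prop-net}
If $X$ satisfies \eqref{X}, its flow is a limit of flows of networks \eqref{net}, in the sense of Definition \ref{def-cv}.
\end{Proposition}

\begin{proof}
Let $\sigma:\R\to\R$ be the inverse of $s\mapsto s+s^3$.

\paragraph{Step 1. Approximation by ridge functions.}
Let $\varphi(s)=\sigma(s+1)-2\sigma(s)+\sigma(s-1)$. This function is not identically zero. It is $O((1+|s|)^{-5/3})$, and so are its derivatives. Choose $\lambda\ne0$ with $\hat\varphi(\lambda)\ne0$. Fourier inversion for the compactly supported field $X_0(y)=X(y)+y$ gives
$$X_0(y)=\frac1{(2\pi)^n\hat\varphi(\lambda)}\int_{\R^n}\hat X_0(\zeta)\int_\R\varphi\Big(\frac{\zeta\cdot y}\lambda+s\Big)e^{-i\lambda s}\,ds\,d\zeta.$$
We truncate the integrals, and take real parts of sufficiently fine Riemann sums. The resulting functions converge to $X_0$ in $C^\infty_{loc}$. They are uniformly bounded on $\R^n$, because $\sum_{l\in\mathbb Z}h|\varphi(s+lh)|\le C$ for all $s$ and all $h\le1$.

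The flow of $X$ is therefore a limit of flows of fields of the form
\begin{equation}\label{ridge}
\tilde X(y)=-y+\sum_{j=1}^{N'}c_j\,\sigma(\ell_j(y)),\qquad c_j\in\R^n,\quad\ell_j\text{ affine}.
\end{equation}
By Lemma \ref{lem-trans} it suffices to treat such a field.

\paragraph{Step 2. A slow-fast network.}
Take unknowns $y,s\in\R^n$ and $z_j=(z_j^1,z_j^2)\in\R^2$, and consider
\begin{align*}
y_i'&=-y_i+\sum_j(c_j)_i\,z_j^1-\eps(y_i^2+s_i^2)y_i,\\
\eps s_i'&=-s_i-\eps^2(y_i^2+s_i^2)s_i,\\
\eps z_j'&=-(1+|z_j|^2)z_j+(\ell_j(y),0).
\end{align*}
In the time $t/\eps$ and in the variables $\xi_i=\eps(y_i,s_i)$ and $\xi_{n+j}=z_j$, this is a network \eqref{net} with $N=n+N'$.

For $\eps\le1$, Young's inequality shows that $\mathcal E=|y|^2+\eps|s|^2+\eps|z|^2$ satisfies $\mathcal E'\le-\mathcal E+C$. Moreover $\eps|s_i|'\le-|s_i|$ and $\eps|z_j|'\le-|z_j|+C(1+|y|)$. Orbits of bounded sets are thus uniformly bounded, and there is a uniform absorbing ball.

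As transverse coordinates we take $s$ and $\tilde z_j=z_j-(\sigma(\ell_j(y)),0)$. The map $z\mapsto|z|^2z$ is monotone, so $\eps|\tilde z_j|'\le-|\tilde z_j|+C\eps$. Hence
$$|s|+|\tilde z|\le C(e^{-t/\eps}+\eps),\qquad y'=\tilde X(y)+O(|\tilde z|+\eps).$$
This gives (a) for $r=0$.

For the derivatives, insert a time parameter $\lambda\in[t_0,t_1]$ as before. Let $(p,q)$ be a derivative of $(y,(s,z))$ with respect to $\lambda$ and the initial data. If the derivatives of lower order are bounded, monotonicity gives
$$|p|'\le C(1+|p|+|q|),\qquad\eps|q|'\le-t_0|q|+C(1+|p|).$$
Thus $|q(t)|\le C(1+\sup_{[0,t]}|p|)$, and Gronwall's lemma bounds $p$ and $q$ uniformly in $\eps$. Induction on the order completes the proof.
\end{proof}

\section{Proof of Theorem \ref{th-main} on inertial manifolds}\label{sec-proof}

By Propositions \ref{prop-net} and \ref{prop-red} and Lemma \ref{lem-trans}, the flow $\Phi$ of $X$ is a limit of semiflows of dissipative Brinkman models on $\cA$. To each of these models we apply the two parts of Proposition \ref{prop-mat}, and then Proposition \ref{prop-hom}. At each of the three stages, Proposition \ref{prop-cv} shows that the approximating models are eventually dissipative and that their semiflows converge. By Lemma \ref{lem-trans}, there are steady configurations whose models \eqref{af}, with lifts $U_k$, satisfy $S_k\leadsto\Phi$.

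We apply Proposition \ref{prop-man} with $k$ large, and set
$$\Psi(y)=U_k+\Theta_k(y,h_k(y)),\qquad Y=Y_k,\qquad\tau=\tau_k.$$
The graph of $h_k$ lies in the range of $\tilde S_k(1)$, so $\Psi$ takes its values in $\cX$. The field $Y$ points inward on $\partial B_2$ because $X$ does. Finally $\Theta_k$ is Lipschitz on bounded sets, so the attraction is exponential in $L^2$. \qed

\section{Proof of Theorem \ref{th-chaos} on chaotic flows}\label{sec-chaos}

\paragraph{Step 1. The vector field.}
Embed $\Sigma$ in $B_{1/2}\subset\R^n$ with codimension at least two. There is a smooth function $F$ which equals $\dist(\cdot,\Sigma)^2$ in a thin tube around $\Sigma$ and equals $|y|^2/2$ for $|y|\ge1$, and whose other critical points are nondegenerate and are not local minima. Indeed $B_1$ minus the tube is a connected cobordism with nonempty lower boundary, and on such a cobordism all critical points of index zero can be cancelled \cite[Theorem 8.1]{Milnor}.

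Extend the Anosov field to a field $X_1$ which is supported in the tube and preserves $F$. Let $X=-\nabla F+\epsilon X_1$, with $\epsilon>0$ so small that $\Sigma$ is normally attracting of order two. Then $X$ satisfies \eqref{X}, and $F$ decreases strictly away from its critical set. The chain recurrent set of $X$ is thus the union of $\Sigma$ and of finitely many unstable hyperbolic zeros.

\paragraph{Step 2. Persistence.}
Apply Theorem \ref{th-main} with $r=2$ and $\delta$ small. The normally attracting manifold $\Sigma$ persists for $Y$ \cite{HPS}. The flow on it is Anosov and is orbit equivalent to the original one, by structural stability \cite{KH}. The hyperbolic zeros persist too. These sets are the maximal invariant sets in fixed disjoint neighbourhoods, and the chain recurrent set is upper semicontinuous. They therefore contain all chain recurrent points of $Y$.

Let $\Lambda$ be the image under $\Psi$ of the perturbed manifold. It is an attractor for the flow on $\Psi(B_2)$, which attracts bounded sets. Hence it is an attractor for \eqref{NS}, and its basin is open. The $\omega$-limit set of any solution lies in $\Psi(B_2)$, and it is connected and chain recurrent \cite{Conley}. This proves (i) and (ii).

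\paragraph{Step 3. Density of the basin.}
Let $U$ be a lift of $u_b$, and denote by $S(t)$ the semiflow on $\cX$. At each of the steady states, the derivative of $S(1)$ is compact and has an eigenvalue of modulus larger than one. The points whose orbits stay near this steady state thus lie in a local centre-stable $C^1$ manifold of positive codimension.

Suppose that the basin of $\Lambda$ is not dense. By (ii) and Baire's theorem, some $S(T)$ maps a nonempty open subset of $U+V(\cF)$ into one of these manifolds. At a point of that subset, the derivative of $S(T)$ does not have dense range in the tangent space of $\cX$. The adjoint linearized equation then has a nonzero solution $\varphi$ which vanishes at time $0$.

The lower order terms of this equation are bounded in $L^2$ by $C\|u(t)\|_{L^\infty}\|\nabla\varphi\|$. Moreover $u\in L^2(0,T;L^\infty)$, since $u$ is a strong solution. Under these conditions backward uniqueness holds, see \cite{BT} or \cite[Chapter III, Section 6]{Temam}. This contradiction proves (iii). \qed

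\appendix

\section{Proof of Proposition \ref{prop-man}}

We drop the index $k$ and the tilde. On $[\frac12,5]\times B_{200}\times\{\|z\|\le1\}$, the system $S$ is $\epsilon$-close in $C^{r+2}$ to $(\Phi^ty,0)$, and $\epsilon\to0$ as $k\to\infty$. By Lemma \ref{lem-trans}, the set $B_2\times\{\|z\|\le1\}$ is absorbing. Let $T=S(1)$. The constants below depend only on $X$ and $r$.

\paragraph{Step 1. An invariant collar.}
For unit vectors $\zeta\in\R^n$, set $p(t,\zeta)=S(t)(e^5\zeta,0)$. For $1\le t\le4$ this map is $C\epsilon$-close in $C^{r+2}$ to $(e^{5-t}\zeta,0)$. Over the shell $3\le|y|\le50$, its image is thus the graph of a map $h_0$ with $\|h_0\|_{C^{r+2}}\le C\epsilon$.

\paragraph{Step 2. The graph transform.}
Let $\mathcal H$ be the set of maps $h:B_{20}\to Z$ with $\|h\|_{C^{r+2}}\le1$ and $h=h_0$ for $|y|\ge4$. It contains a cut-off of $h_0$. For $h\in\mathcal H$, let $f_h(y)$ be the first component of $T(y,h(y))$. This map is $C\epsilon$-close to $\Phi^1$ in $C^{r+2}$. It is therefore an embedding, and $B_7\subset f_h(B_{20})\subset B_8$. Hence $T$ maps the graph of $h$ onto the graph of a map with $C^{r+2}$ norm at most $C\epsilon$.

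If $|f_h(y)|\ge4$, then $|y|\ge10$. In that case $(y,h(y))=p(t,\zeta)$ with $t\le3$, and its image $p(t+1,\zeta)$ lies on the graph of $h_0$. The new map can thus be extended by $h_0$ to an element $\Gamma h$ of $\mathcal H$.

Let $(y',z')=T(y,z)$, where $y\in B_{20}$ and $\|z\|\le1$. Since $\partial_zT=O(\epsilon)$,
\begin{equation}\label{contr}
\|z'-\Gamma h(y')\|\le C\epsilon\,\|z-h(y)\|.
\end{equation}
So $\Gamma$ is a contraction for the uniform norm. By interpolation, its iterates converge in $C^{r+1}$ to a map $h$ with $\|h\|_{C^{r+1}}\le C\epsilon$. The graph $\mathcal M$ of $h$ satisfies $T\mathcal M\subset\mathcal M$, and \eqref{contr} holds with $\Gamma h=h$. The part of $\mathcal M$ over $B_2$ thus attracts bounded sets exponentially. Every point of $\mathcal M$ over $B_7$ has a preimage under $T$ in $\mathcal M$.

\paragraph{Step 3. Invariance under the semiflow.}
Let $u\in\mathcal M$ lie over $B_7$, and let $0<t\le1$. We follow the successive preimages of $u$ in $\mathcal M$.

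Suppose one of them does not lie over $B_7$. It is then in the collar, and $u=p(s,\zeta)$ with $s\ge2.1$. The points $p(s,\zeta)$ belong to $\mathcal M$ for $2.1\le s\le3.1$, and hence for all $s\ge2.1$. Thus $S(t)u\in\mathcal M$.

Otherwise $u=T^lu_l$ with $u_l\in\mathcal M$ over $B_7$, for every $l$. Then $S(t)u=T^{l-1}S(1+t)u_l$. Letting $l\to\infty$ and using \eqref{contr}, we obtain again $S(t)u\in\mathcal M$.

\paragraph{Step 4. The reduced field.}
For $y\in B_7$ let $\bar y=f_h^{-1}(y)$, so that $S(t)(y,h(y))=S(1+t)(\bar y,h(\bar y))$. Define $Y(y)$ as the derivative at $t=0$ of the first component of the right side. This field generates the motion on $\mathcal M$ over $B_7$. It is $C\epsilon$-close in $C^r$ to $\partial_t\Phi^{1+t}(\Phi^{-1}y)|_{t=0}=X(y)$. In particular it points inward on $\partial B_2$, so the graph over $B_2$ is positively invariant. \qed

\end{document}
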